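# Every hyperfinite factor can be self-tested

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every hyperfinite factor with separable predual is self-tested by a bipartite correlation with finitely many questions and answers. All commuting operator strategies that realize the correlation agree on their cyclic subspace, where Alice's measurements generate the given factor and Bob's generate its commutant. In particular, a finite table of classical statistics can certify infinitely many EPR pairs, a universal embezzler of entanglement, or any prescribed hyperfinite factor of type $\mathrm{III}_0$.

We first extend the link between synchronous correlations and traces to states that are not tracial. We then use two squeezed modes to replace a countable list of operator relations by finitely many moment conditions.

The same method shows that a factor of type $\mathrm{II}_\infty$, hyperfinite or not, can be self-tested if and only if it has a real structure.

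## 1. Introduction

A correlation between two non-communicating players is a *self-test* if it determines the state and the measurements that produce it [MY04]. In finite dimensions much is known. Every pure bipartite entangled state can be self-tested [CGS17], and so can every real projective measurement [CMV24]. A bounded number of questions and answers already suffices for maximally entangled states of unbounded dimension [Fu22, MPS24].

Less is known in infinite dimensions. Coladangelo and Stark treated states of infinite Schmidt rank using infinitely many questions or answers [CS17], and later found a finite correlation that requires such a state [CS20]. Paddock, Slofstra, Zhao and Zhou defined self-testing in the commuting operator model [PSZZ24].

In that model a player's measurements can generate a factor of any type, and the type has an operational meaning. Infinitely many EPR pairs give the hyperfinite $\mathrm{II}_1$ factor, while type $\mathrm{III}_1$ characterizes the universal embezzlers of entanglement [LSWW24]. There are rigidity theorems for exact embezzlement [CLP17, Liu25, Har26], in which type $\mathrm{III}$ factors appear, but these protocols use trusted quantum registers. This leaves a basic question: which factors can be self-tested by finitely many classical probabilities? We answer it for all hyperfinite factors.

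**Theorem A (Main result).** *Every hyperfinite factor with separable predual can be self-tested. For infinite-dimensional factors, the numbers of questions and answers are bounded by an absolute constant.*

Thus Bell scenarios of bounded size distinguish all factors in the Connes–Haagerup–Krieger classification of infinite-dimensional hyperfinite factors. We know of no earlier finite correlation that was shown to self-test a factor of type $\mathrm{III}$.

The proof uses several known tools. Synchronous correlations give traces [PSSTW16], and their entries detect linear relations between projections [MPS24]. For non-tracial states we use the sum of squares of Barizien, Sekatski and Bancal [BSB24]. Encoding conjugation by commutation with the help of an extra qubit is a variant of a device of Slofstra [Slo19]. Finally, we let an entangled register select which relation is checked, in the spirit of introspection [JNVWY20].

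### Additional results

First, two familiar states are self-tested exactly, with no auxiliary system.

**Theorem B.** *Each of the following states is self-tested by a finite correlation:*

*(a) the infinite tensor product of EPR pairs;*

*(b) the two-mode squeezed vacuum $\sqrt{1-\mu}\sum_{n\ge0}\mu^{n/2}|n\rangle|n\rangle$, for every $\mu\in(0,1)$.*

Second, correlations do not change under complex conjugation. A self-tested factor must therefore have a *real structure*, that is, a conjugate-linear $*$-automorphism $\kappa$ with $\kappa^2=\mathrm{id}$. Some factors have none [Con75]. In type $\mathrm{II}_\infty$ this is the only obstruction.

**Theorem C.** *A factor of type $\mathrm{II}_\infty$ with separable predual can be self-tested if and only if it has a real structure.*

For example, $B(\ell^2)\bar\otimes L(\Gamma)$ can be self-tested for every countably infinite ICC group $\Gamma$, with no finiteness or computability assumption on $\Gamma$.

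Theorems A and C both rest on the following result. Given a faithful normal state $\varphi$ on $M$, we say that $x\in M$ has *weight* $\lambda>0$ if $\varphi(xy)=\lambda\varphi(yx)$ for all $y\in M$.

**Theorem D.** *Let $M$ be a factor with separable predual, with a faithful normal state $\varphi$ and a real structure $\kappa$ such that $\varphi\circ\kappa=\overline{\varphi}$. Suppose that $M$ is generated by elements whose weights lie in a finitely generated subgroup $\Lambda\subseteq(0,\infty)$. Then $(B(\ell^2)\bar\otimes M,\omega\otimes\varphi)$ can be self-tested for some faithful normal state $\omega$. The number of questions is bounded in terms of the rank of $\Lambda$, and each question has at most nine answers.*

This applies, for instance, to the infinite tensor power of any finite-dimensional pure bipartite state.

### Organization of the paper

Definitions are collected in §2. In §3 we construct a correlation that certifies weights, commutation relations and moments of order two, and we prove Theorem B(b). In §4 we extend this to moments of any order and prove Theorem B(a). Theorem D is proved in §5. We deduce Theorem A in §6 and Theorem C in §7.

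## 2. Preliminaries

A *pair* $(M,\varphi)$ is a von Neumann algebra with separable predual together with a faithful normal state. Isomorphisms of pairs preserve the state. If generating families of two pairs have the same $*$-moments, then there is an isomorphism matching the families, by uniqueness of the GNS representation. A *reflection* is a self-adjoint unitary. We write $\mathbb N=\{0,1,2,\dots\}$.

**Definition 2.1.** Fix finite sets of questions and answers. A *strategy* consists of a Hilbert space $H$, a unit vector $\psi$, and POVMs $(A^i_a)_a$ for Alice and $(B^j_b)_b$ for Bob, such that Alice's operators commute with Bob's. Its *correlation* is the table of numbers $\langle\psi,A^i_aB^j_b\psi\rangle$. Its *cyclic part* is its restriction to the smallest closed subspace that contains $\psi$ and is invariant under all these operators.

**Definition 2.2** (cf. [PSZZ24]). The correlation of a strategy is a *self-test* if all strategies with this correlation have unitarily equivalent cyclic parts. It *self-tests* $(M,\varphi)$ if, in addition, the following hold on the cyclic part:

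- Alice's von Neumann algebra, with the vector state of $\psi$, is isomorphic to $(M,\varphi)$;
- Bob's von Neumann algebra is its commutant, and $\psi$ is cyclic for both.

We say that $M$ *can be self-tested* if some correlation self-tests $(M,\varphi)$ for some $\varphi$.

Elements of weight $1$ are called *static*. They form the centralizer of $\varphi$, a von Neumann subalgebra on which $\varphi$ is a trace. Weights multiply under products and are inverted by adjoints. If $x$ has weight $\lambda\ne1$, then $\varphi(x)=0$.

Let $\Omega$ be the GNS vector of $(M,\varphi)$, with modular operator $\Delta$ and modular conjugation $J$. Then $JMJ=M'$ and $J\Delta^{1/2}x\Omega=x^*\Omega$ [Tak03]. If $x$ has weight $\lambda$, then $\Delta x\Omega=\lambda x\Omega$, and so
$$JxJ\,\Omega=\lambda^{-1/2}x^*\Omega. \tag{2.1}$$

**Definition 2.3.** *Modes* in a pair $(M,\varphi)$ are isometries $T_1,\dots,T_d$ of weights $\mu_1,\dots,\mu_d\in(0,1)$ such that $T_i$ commutes with $T_j$ and $T_j^*$ for $i\ne j$. We write $\theta_j(x)=T_jxT_j^*$.

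The basic example is given by the coordinate shifts of $\ell^2(\mathbb N^d)$. Here the state $\omega_\mu$ has a diagonal density matrix with entries proportional to $\mu^a=\prod_j\mu_j^{a_j}$. For $d=1$, its GNS vector is the two-mode squeezed vacuum.

**Lemma 2.4.** *Let $T_1,\dots,T_d$ be modes in $(M,\varphi)$, and let $N$ be the relative commutant of the algebra they generate. Then*
$$(M,\varphi)=\big(B(\ell^2(\mathbb N^d))\bar\otimes N,\ \omega_\mu\otimes\varphi|_N\big),$$
*and the $T_j$ are the coordinate shifts.*

*Proof.* Since $\varphi(T_j^nT_j^{*n})=\mu_j^n$, the projections $T_j^nT_j^{*n}$ decrease to $0$. Put $e=\prod_j(1-T_jT_j^*)$. The elements $E_{ab}=T^aeT^{*b}$, for $a,b\in\mathbb N^d$, are then matrix units with $\sum_aE_{aa}=1$. This gives the tensor decomposition. For $y\in N$, using that $e$ is static,
$$\varphi(E_{ab}y)=\mu^a\varphi(eT^{*b}T^ae\,y)=\delta_{ab}\,\mu^a\varphi(ey).$$
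Hence the state is the stated product. ∎

## 3. A correlation that certifies weights, commutation and pair moments

**Definition 3.1.** A *measurement system* is a pair $(M,\varphi)$ with finite families $P$ and $V$ that together generate $M$, such that:

- $P$ consists of static projections and contains $1$;
- each $v\in V$ is a partial isometry with a specified weight $\lambda_v$;
- $s_v=v^*v$, $r_v=vv^*$ and $e_v=s_v+r_v$ are specified members of $P$. In particular, $s_vr_v=0$.

The *observables* of the system are the members of $P$ and the elements $x_v=v+v^*$. They generate $M$, since $v=r_vx_vs_v$. We also put $z_v=s_v-r_v$.

**Definition 3.2.** A *replica* of a measurement system is a measurement system $(\tilde M,\tilde\varphi,\tilde P,\tilde V)$ with the same index sets, the same weights and the same indices for $s_v,r_v,e_v$, such that:

1. $\tilde\varphi(\tilde p\tilde q)=\varphi(pq)$ for all $p,q\in P$;
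2. whenever two observables commute in $M$, their counterparts commute in $\tilde M$.

A relation *persists* if it holds in every replica. The system is *rigid* if every replica is its image under an isomorphism.

Every real linear relation $\ell=0$ between members of $P$ persists, because it is equivalent to $\varphi(\ell^2)=0$. Every inequality $p\le q$ in $P$ persists, because it is equivalent to $\varphi(pq)=\varphi(p)$.

**Definition 3.3.** For $v\in V$ of weight $\lambda$, put
$$\gamma=\frac{1-\lambda}{1+\lambda},\qquad \delta=\frac{2\sqrt\lambda}{1+\lambda},\qquad \alpha=\sqrt{\frac{1+\gamma^2}2},\qquad \beta=\frac{\delta}{\sqrt2}.$$
Then $\gamma^2+\delta^2=\alpha^2+\beta^2=1$ and $|\gamma|<1$. The *standard strategy* of the system uses the GNS space of $\varphi$, the vector $\Omega$, and the following projective measurements.

- Alice has a question for each set $Q$ consisting of one observable or of two commuting observables. She measures them jointly. Each $p\in P$ takes values in $\{0,1\}$, and each $x_v$ in $\{-1,0,1\}$.
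- Bob has a question for each $p\in P$, on which he measures $JpJ$.
- Bob has two questions for each $v\in V$, on which he measures $B_{v,\pm}=J(\alpha z_v\pm\beta x_v)J$.

The elements $x_v$ and $z_v$ anticommute and both square to $e_v$. Hence $B_{v,\pm}^2=Je_vJ$, and $B_{v,\pm}$ takes values in $\{-1,0,1\}$.

**Theorem 3.4.** *The correlation of the standard strategy of a rigid measurement system self-tests $(M,\varphi)$.*

We first record a consequence, which includes Theorem B(b). The pairing of even and odd levels in its proof comes from [CS20].

**Corollary 3.5.** *The pairs $(M_n(\mathbb C),\mathrm{tr})$ and $(B(\ell^2(\mathbb N)),\omega_\mu)$ can be self-tested.*

*Proof.* For $M_n(\mathbb C)$, let $V$ consist of the matrix units $E_{j1}$ with $j\ge2$. Let $P$ consist of $1$, all $E_{jj}$, and the sums $E_{11}+E_{jj}$ with $j\ge 2$. Every replica is again generated by static $n\times n$ matrix units, so the system is rigid.

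For the second pair, let $T$ be the shift. Let $p_0,p_{\rm ev},p_{\rm odd}$ project onto level $0$, the even levels and the odd levels. Take
$$V=\{Tp_{\rm ev},\,Tp_{\rm odd}\},\qquad P=\{1,\,p_0,\,1-p_0,\,p_{\rm ev},\,p_{\rm odd},\,p_{\rm ev}-p_0\}.$$
In a replica, the sum $\tilde T$ of the two partial isometries is an isometry of weight $\mu$ with range projection $1-\tilde p_0$. By Lemma 2.4 it is a shift. We have
$$\tilde p_0\le\tilde p_{\rm ev},\qquad \tilde T\tilde p_{\rm ev}=\tilde p_{\rm odd}\tilde T,\qquad \tilde T\tilde p_{\rm odd}=\tilde p_{\rm ev}\tilde T.$$
So $\tilde p_{\rm ev}$ projects onto the even levels of this shift, which determines all generators. The system is therefore rigid. ∎

*Proof of Theorem 3.4.* Take any strategy $(H,\psi)$ with the given correlation, and write $\langle y\rangle=\langle\psi,y\psi\rangle$. Until Step 5, assume that its measurements are projective.

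Alice's question $Q$ gives commuting self-adjoint operators $g^Q$, one for each $g\in Q$. We abbreviate $g^{\{g\}}$ to $g$. Thus $p,x_v,s_v,r_v,e_v$ and $z_v=s_v-r_v$ now denote operators on $H$, except inside $\varphi(\cdot)$. Bob's questions give projections $\hat p$ and self-adjoint operators $B_{v,\pm}=B_{v,\pm}^3$.

*Step 1: Identities on the vector $\psi$.*

Fix $v\in V$ and a question $Q$ containing $x_v$. Drop the index $v$, write $x=x_v^Q$, and set
$$Z=\frac{B_++B_-}{2\alpha},\qquad X=\frac{B_+-B_-}{2\beta}.$$
If $E$ is a sum of projections from one of Alice's measurements and $F$ is such a sum for Bob, then $\|(E-F)\psi\|^2$ is determined by the correlation. Comparison with the standard strategy and (2.1) gives
$$p^{Q'}\psi=\hat p\psi\quad\text{for all questions }Q'\text{ and }p\in P\cap Q',\qquad x^2\psi=e\psi=B_\pm^2\psi. \tag{3.1}$$
In particular, $\langle pq\rangle=\langle p\hat q\rangle=\varphi(pq)$ for $p,q\in P$. Hence $\langle z^2\rangle=\varphi(e)$.

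Since $\varphi(r)=\lambda\varphi(s)$, equation (2.1) also gives the following values in the standard strategy:
$$\langle zZ\rangle=\varphi(e),\qquad \langle Z\rangle=\gamma\varphi(e),\qquad \langle xX\rangle=\lambda^{-1/2}\varphi(r)+\lambda^{1/2}\varphi(s)=\delta\varphi(e).$$
These quantities are linear in the correlation, so they have the same values in our strategy.

Next, we have the operator identities
$$(1+\gamma^2)Z^2+\delta^2X^2=B_+^2+B_-^2,\qquad XZ+ZX=\frac{B_+^2-B_-^2}{2\alpha\beta}.$$
By (3.1), $(XZ+ZX)\psi=0$. Moreover $x^2B_\pm\psi=B_\pm^3\psi=B_\pm\psi$, so $x^2Z\psi=Z\psi$. Expanding the sum of squares from [BSB24], we obtain
$$\begin{aligned}
&\|(z-Z)\psi\|^2+\|(x-\delta X-\gamma xZ)\psi\|^2\\
&\qquad=\langle z^2+x^2+B_+^2+B_-^2\rangle-2\langle zZ+\delta xX+\gamma Z\rangle\\
&\qquad=4\varphi(e)-2(1+\delta^2+\gamma^2)\varphi(e)=0.
\end{aligned}$$
Therefore
$$Z\psi=z\psi,\qquad \delta X\psi=x(1-\gamma z)\psi. \tag{3.2}$$
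Put $\hat z=\hat s-\hat r$. Then $xz\psi=\hat zx\psi$ and $\|\gamma\hat z\|<1$, so
$$x\psi=\delta(1-\gamma\hat z)^{-1}X\psi. \tag{3.3}$$

*Step 2: The vector $\psi$ is cyclic for each player.*

Let $\mathcal A$ and $\mathcal B$ be the C\*-algebras of Alice and Bob. Because they commute, $\{a\in\mathcal A:a\psi\in\mathcal B\psi\}$ is a subalgebra of $\mathcal A$. It is dense by (3.1) and (3.3). The symmetric statement follows from (3.1) and (3.2). Hence the cyclic part lives on
$$K=\overline{\mathcal A\psi}=\overline{\mathcal B\psi}. \tag{3.4}$$
Restrict to $K$, and let $\tilde M$ be Alice's von Neumann algebra. An element of $\tilde M$ that annihilates $\psi$ annihilates $\mathcal B\psi$, so it is zero. Thus the vector state $\tilde\varphi$ on $\tilde M$ is faithful.

*Step 3: Alice's operators form a replica.*

By (3.1) and (3.3), the vector $g^Q\psi$ does not depend on $Q$. Hence $g^Q=g$, and the required commutation relations hold. Each $p\in P$ is static, since
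$$\tilde\varphi(py)=\langle\hat p\psi,y\psi\rangle=\langle\psi,y\hat p\psi\rangle=\tilde\varphi(yp).$$
The pair moments were computed in Step 1. They imply $e=s+r$, and (3.1) gives $x^2=e$. By (3.2),
$$0=\delta(XZ+ZX)\psi=(zx+xz)(1-\gamma z)\psi.$$
Since $1-\gamma z$ is invertible, $zx+xz=0$. It follows that $\tilde v=rxs$ satisfies $x=\tilde v+\tilde v^*$, $\tilde v^*\tilde v=s$ and $\tilde v\tilde v^*=r$.

To find the weight of $\tilde v$, put
$$m=x(1-\gamma z)=(1-\gamma)\tilde v+(1+\gamma)\tilde v^*.$$
We have $m\psi=\delta X\psi$, where $X$ is self-adjoint and commutes with $\tilde M$. Hence $\tilde\varphi(m^*y)=\tilde\varphi(ym)$ for all $y\in\tilde M$. Replace $y$ by $syr$ and use that $s$ and $r$ are static. This gives
$$(1+\gamma)\tilde\varphi(\tilde vy)=(1-\gamma)\tilde\varphi(y\tilde v).$$
So $\tilde v$ has weight $(1-\gamma)/(1+\gamma)=\lambda$, and we have a replica.

*Step 4: Equivalence with the standard strategy.*

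By rigidity and (3.4), there is a unitary from the GNS space of $\varphi$ onto $K$ that sends $\Omega$ to $\psi$ and intertwines Alice's measurements. An operator commuting with Alice's algebra is determined by its value on the cyclic vector. For Bob's observables these values are given by (3.1) and (3.2), which hold in both strategies. So the unitary also intertwines Bob's measurements. In the standard strategy, these generate $JMJ=M'$.

*Step 5: General POVMs.*

Let $(A_a)_{a=1}^n$ be one of Alice's POVMs. Index the matrix units of $M_{n+1}(\mathbb C)$ from $0$, and put
$$W=\sum_{a=1}^n A_a^{1/2}\otimes E_{a0},\qquad U=W+W^*+1-WW^*-W^*W.$$
Then $U$ is a reflection. The projections $U(E_{00}+E_{11})U$ and $UE_{aa}U$, for $a\ge2$, form a projective measurement whose $(0,0)$ entries are the $A_a$.

Do this for all questions, using one auxiliary space $L_A$ for Alice and one $L_B$ for Bob. Unused basis vectors are assigned to the first outcome. We obtain a projective strategy on $H\otimes L_A\otimes L_B$, with vector $\psi\otimes|0\rangle\otimes|0\rangle$ and the same correlation.

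By (3.4), its cyclic subspace lies in both $H\otimes L_A\otimes|0\rangle$ and $H\otimes|0\rangle\otimes L_B$. It therefore lies in $H\otimes|0\rangle\otimes|0\rangle$. On this invariant subspace, the dilated operators agree with their compressions to $H$. Hence the original strategy has the same cyclic part as the dilated one, and Step 4 applies. ∎

## 4. Passing from pair moments to moments of any order

**Definition 4.1.** A *mode system* consists of a pair $(M,\varphi)$, modes $T_1,\dots,T_d$ with $d\ge0$, and reflections $R_1,\dots,R_n\in M_2(M)$ with static entries. The modes and the entries are required to generate $M$. The *signature* of the system is the number $n$ together with the weights of the modes.

A *static polynomial* is a noncommutative polynomial with real coefficients in the entries $x$ of the $R_i$, the elements $\theta_j(x)$, and the projections $\theta_j(1)$. A *condition* is an equation $\operatorname{Re}\varphi(f)=c$, where $f$ is a static polynomial and $c\in\mathbb R$.

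The system is *finitely determined* if finitely many conditions characterize it up to isomorphism among mode systems of its signature.

An operator relation $f=0$ counts as a condition, since it is equivalent to $\varphi(f^*f)=0$.

**Theorem 4.2.** *If a mode system on $(M,\varphi)$ is finitely determined, then $(M_k(\mathbb C)\otimes M,\mathrm{tr}\otimes\varphi)$ can be self-tested, where $k=2^{d+3}$. The number of questions is bounded in terms of $d$, $n$ and the monomials that occur in the conditions.*

To prove this we build a measurement system by *listing* static projections, that is, by adding them to $P$. To list a reflection $t$ means to list $(1+t)/2$. For reflections $b,c$ that commute with a reflection $Z$, write
$$b\oplus_Zc=\tfrac12(1+Z)b+\tfrac12(1-Z)c.$$

**Lemma 4.3.** *Suppose that one of the following relations holds between listed reflections.*

*(a) $c=ab$, where $a$ and $b$ commute.*

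*(b) $a=b\oplus_Zc$, where $b$ and $c$ commute with $Z$.*

*(c) $ab=-ba$.*

*(d) $c=aba$, where $a,b,c$ commute with two anticommuting listed reflections $X,Z$.*

*Then we can list finitely many polynomials in these reflections so that the relation persists, and so do the formulas for the newly listed elements.*

*Proof.* Suppose that $p,q\in P$ commute, and list $t=pq$. In a replica, $\tilde t$ lies below the commuting projections $\tilde p$ and $\tilde q$, and $\tilde\varphi(\tilde t)=\tilde\varphi(\tilde p\tilde q)$. Hence $\tilde t=\tilde p\tilde q$. Relations (a) and (b) are linear once such products are listed.

For (c), list $(a+b)/\sqrt2$. Its linear defining formula persists, and it is a reflection precisely when $a$ and $b$ anticommute.

For (d), apply (c) to $X,Z$, and use (a) and (b) to list $Xa$ and $b\oplus_Zc$. The identity
$$(Xa)(b\oplus_Zc)(Xa)=(aca)\oplus_Z(aba)$$
holds in the system and in every replica. So the two listed reflections commute exactly when $c=aba$. Commutation persists by definition. ∎

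*Proof of Theorem 4.2.* View $M_k(\mathbb C)$ as the algebra of qubits $0,\dots,d+2$, with Pauli reflections $X_q,Z_q$ and matrix units $E^q_{ab}$. We construct a measurement system on $M_k(\mathbb C)\otimes M$ and follow each addition in an arbitrary replica.

*Step 1: The qubits and the reflections.* List all $X_q,Z_q$, and make their anticommutation persist. In the replica they generate a static copy of $M_k(\mathbb C)$. The replica therefore has the form $(M_k(\mathbb C)\otimes\tilde M,\mathrm{tr}\otimes\tilde\varphi)$.

List each $R_i$, using qubit $0$ for its matrix index. It commutes with the other qubits. So its counterpart is a reflection $\tilde R_i\in M_2(\tilde M)$ with static entries.

*Step 2: The modes.* Let $V$ consist of the elements $v_j=E^j_{10}\otimes T_j$. List $\theta_j(1)$, the source $E^j_{00}$ of $v_j$, its range $E^j_{11}\theta_j(1)$, and the sum of source and range. Make these formulas persist as in Lemma 4.3.

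The observable $x_{v_j}$ commutes with every qubit other than $j$. Hence $\tilde v_j=E^j_{10}\otimes\tilde T_j$ for an isometry $\tilde T_j\in\tilde M$, whose range projection is the counterpart of $\theta_j(1)$. The identity $\tilde T_j=X_j\tilde v_j+\tilde v_jX_j$ shows that $\tilde T_j$ has the same weight as $T_j$.

For $i\ne j$, the observables $x_{v_i}$ and $x_{v_j}$ commute. Comparing matrix entries in the replica shows that $\tilde T_i$ commutes with $\tilde T_j$ and $\tilde T_j^*$. Thus the $\tilde T_j$ are modes.

*Step 3: The maps $\theta_j$.* Apply $\theta_j$ to matrices entrywise, and list the reflections
$$R_{ij}=\theta_j(R_i)+1-\theta_j(1)\qquad\text{and}\qquad R_i\oplus_{Z_j}R_{ij},$$
using Lemma 4.3(b) for the second. Its commutation with $x_{v_j}$ is equivalent to $T_jR_i=R_{ij}T_j$, so this equation persists. The inequality $1-\theta_j(1)\le(1+R_{ij})/2$ also persists. Together they imply the formula for $R_{ij}$.

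*Step 4: The conditions.* Every static polynomial is a real linear combination of words in the reflections $X_0$, $Z_0$, $R_i$, $R_{ij}$ and $2\theta_j(1)-1$. For such a word $u$, put
$$H_u=E^{d+1}_{10}u+E^{d+1}_{01}u^*.$$
The empty word gives $X_{d+1}$. For a letter $t$, we have $H_{tu}=C_tH_uC_t$, where $C_t=1\oplus_{Z_{d+1}}t$. All these reflections commute with qubit $d+2$. By Lemma 4.3(b) and (d), we can list $H_u$ for each word in the conditions so that its formula persists. Now
$$\operatorname{Re}(\mathrm{tr}\otimes\varphi)(u)=(\mathrm{tr}\otimes\varphi)(X_{d+1}H_u),$$
and the right-hand side is determined by pair moments. So the $\tilde T_j$ and $\tilde R_i$ satisfy all the conditions.

Every generator of the replica is given by its original formula in the qubits, the $\tilde T_j$ and the $\tilde R_i$. Hence the latter form a mode system on $\tilde M$, which is isomorphic to the given one. The measurement system is therefore rigid, and Theorem 3.4 applies. ∎

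We will often specify a unitary $u=c+is$ by the reflection $\left(\begin{smallmatrix}c&s\\s&-c\end{smallmatrix}\right)$, and then call $u$ a *phase*. A matrix of this shape is a reflection precisely when $c,s$ are commuting self-adjoint elements with $c^2+s^2=1$. The shape itself is imposed by two conditions.

**Corollary 4.4.** *The hyperfinite $\mathrm{II}_1$ factor $(\mathcal R,\tau)$ can be self-tested.*

*Proof.* Let $\xi=e^{i}$. The irrational rotation algebra, generated by unitaries with $uwu^*=\xi w$, has a unique trace. Its weak closure in that trace is $\mathcal R$.

Take no modes, the phase $w=c+is$, and the reflection $\left(\begin{smallmatrix}0&u\\u^*&0\end{smallmatrix}\right)$. Impose these two shapes and the relations
$$ucu^*=(\operatorname{Re}\xi)c-(\operatorname{Im}\xi)s,\qquad usu^*=(\operatorname{Im}\xi)c+(\operatorname{Re}\xi)s.$$
The state of a system without modes is a trace, so these conditions determine the system. Apply Theorem 4.2 and use $M_k(\mathbb C)\otimes\mathcal R\cong\mathcal R$. ∎

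Since $(\mathcal R,\tau)\cong\bigotimes_{\mathbb N}(M_2(\mathbb C),\mathrm{tr})$, this proves Theorem B(a).

## 5. A finitely determined system for a real almost periodic factor

Throughout this section, $M,\varphi,\kappa,\Lambda$ are as in Theorem D. We first describe an amplification of $M$ by countably many relations and one moment. We then reduce this description to finitely many conditions.

### 5.1. A description by countably many relations and one moment

The group $\Lambda$ is free abelian. Choose a basis $\mu_1,\dots,\mu_d\in(0,1)$, and put
$$(M_1,\varphi_1)=\big(B(\ell^2(\mathbb N^d))\bar\otimes M,\ \omega_\mu\otimes\varphi\big).$$
Let $S_1,\dots,S_d$ be the shifts, and write $\sigma_j(x)=S_jxS_j^*$. Extend $\kappa$ to $M_1$ by conjugating matrix entries. We call an element *real* if it is fixed by $\kappa$.

If $x\in M$ has weight $\lambda$, then so does $\kappa(x)$. Hence $M$ is generated by real elements with weights in $\Lambda$. If such an element $x$ has weight $\mu^{b-a}$, with $a,b\in\mathbb N^d$, then $E_{ab}\otimes x$ is real and static. So $M_1$ is generated by the $S_j$ and countably many real static elements.

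Let $C$ be the smallest unital C\*-algebra that contains these static elements and is closed under $\sigma_j$ and $x\mapsto S_j^*xS_j$. It is separable and $\kappa$-invariant, and consists of static elements. Each $\sigma_j$ maps $C$ isomorphically onto the corner $\sigma_j(1)C\sigma_j(1)$.

Let $\mathcal K$ be the set of tracial states $\tau$ on $C$ such that $\tau\circ\sigma_j=\mu_j\tau$ for all $j$. It contains $\tau_0=\varphi_1|_C$.

**Lemma 5.1.** *There is a real self-adjoint contraction $a_0\in C$ such that $\tau(a_0)>\tau_0(a_0)$ for all $\tau\in\mathcal K\setminus\{\tau_0\}$.*

*Proof.* We first show that $\tau_0$ is extreme in $\mathcal K$. Suppose that $\tau\in\mathcal K$ and $\tau\le2\tau_0$. Then $\tau=\varphi_1(h\,\cdot)$ for a positive central element $h$ of the weak closure of $C$. For $y\in C$,
$$\mu_j\varphi_1(hy)=\varphi_1(hS_jyS_j^*)=\mu_j\varphi_1(S_j^*hS_j\,y).$$
Hence $S_j^*hS_j=h$. Since $h$ commutes with $S_jS_j^*\in C$, it follows that $hS_j=S_jh$. Thus $h$ is central in the factor $M_1$, and $\tau=\tau_0$.

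Next, let $\mathcal E$ be the weak\*-closed real space of bounded self-adjoint tracial functionals on $C$ with $\tau\circ\sigma_j=\mu_j\tau$ for all $j$. The bounded self-adjoint tracial functionals form a vector lattice. The Jordan parts $\tau_\pm$ of such a functional have orthogonal central supports in $C^{**}$, so Jordan decomposition commutes with restriction to a corner. For $\tau\in\mathcal E$, this gives
$$\tau_\pm\circ\sigma_j=(\tau\circ\sigma_j)_\pm=\mu_j\tau_\pm.$$
Therefore $\mathcal E$ is a sublattice, its unit ball is $\operatorname{conv}(\mathcal K\cup-\mathcal K)$, and $\mathcal K$ is a metrizable Choquet simplex.

Every extreme point of a metrizable Choquet simplex is the unique minimizer of some continuous affine function ([Dav67]; see also [Alf71, §II.5]). Take such a function for $\tau_0$. Its linear extension to $\mathcal E$ is weak\*-continuous on the unit ball. By the Krein–Šmulian and Hahn–Banach theorems, it is evaluation at a self-adjoint element $a\in C$.

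The map $\tau\mapsto\overline{\tau\circ\kappa}$ permutes $\mathcal K$ and fixes $\tau_0$. So a small positive multiple of $a+\kappa(a)$ has the required properties. ∎

Let $C^\kappa$ be the set of real elements of $C$. Choose a countable dense unital $*$-subalgebra $D\subseteq C^\kappa$ over $\mathbb Q$ that contains $a_0$, is closed under the $\sigma_j$, and contains $(1-x^*x)^{1/2}$ for each of its contractions $x$.

Enumerate the reflections in $M_2(D)$ as $g_0,g_1,\dots$. Every contraction $x\in D$ is an entry of one of them, namely
$$\begin{pmatrix}(1-xx^*)^{1/2}&x\\x^*&-(1-x^*x)^{1/2}\end{pmatrix}.$$
We arrange that $(g_0)_{12}=a_0$.

**Definition 5.2.** An *elementary relation* on an ordered triple of $2\times2$ reflections is one of the equations
$$x=1,\quad x=y,\quad x=-y,\quad x=y^*,\quad x=yz,\quad 2x=y+z,\quad x=\sigma_j(y),$$
where $x,y,z$ are specified entries of the first, second and third reflection. Its *type* is the equation together with the positions of these entries. The number of types is finite and depends only on $d$.

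**Lemma 5.3.** *Let $(N,\chi)$ be generated by modes $\tilde S_1,\dots,\tilde S_d$ of weights $\mu_1,\dots,\mu_d$ and by the entries of reflections $\tilde g_0,\tilde g_1,\dots\in M_2(N)$. Suppose that:*

- *these entries are static;*
- *every elementary relation that holds for a triple of the $g_n$ holds for the corresponding $\tilde g_n$, with $\tilde S_j$ in place of $S_j$;*
- *$\operatorname{Re}\chi((\tilde g_0)_{12})=\tau_0(a_0)$.*

*Then there is an isomorphism $(M_1,\varphi_1)\to(N,\chi)$ sending $S_j$ to $\tilde S_j$ and $g_n$ to $\tilde g_n$.*

*Proof.* Send each entry of $g_n$ to the same entry of $\tilde g_n$. By the relations $x=y$, this defines a map $\pi$ from the contractions in $D$ to the contractions in $N$. It preserves $1$, negatives, adjoints, products and midpoints. In particular, $\pi(0)=0$ and $\pi(x/2)=\pi(x)/2$.

The formula $\pi(x)=2^k\pi(2^{-k}x)$, for large $k$, therefore extends $\pi$ to a $*$-homomorphism of rings on $D$. This extension is $\mathbb Q$-linear and sends contractions to contractions, so it is contractive. It extends by continuity to $C^\kappa$, and then complex-linearly to $C=C^\kappa\oplus iC^\kappa$. It satisfies
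$$\pi(\sigma_j(y))=\tilde S_j\pi(y)\tilde S_j^*.$$
Hence $\chi\circ\pi\in\mathcal K$, and Lemma 5.1 gives $\chi\circ\pi=\tau_0$.

We now compute all moments. We have
$$\tilde S_j\pi(y)=\pi(\sigma_j(y))\tilde S_j,\qquad \pi(y)\tilde S_j^*=\tilde S_j^*\pi(\sigma_j(y)),\qquad \tilde S_j\tilde S_j^*=\pi(\sigma_j(1)).$$
Together with the commutation of distinct modes, these identities rewrite every word in the generators as $\tilde S^{*a}\pi(y)\tilde S^b$. Here $a,b\in\mathbb N^d$ and $y\in C$ depend only on the word.

If $a\ne b$, this element has weight $\mu^{b-a}\ne1$, so its expectation is zero. If $a=b$, its expectation is $\mu^{-a}\tau_0(y\,\sigma^a(1))$. The same computation applies in $M_1$. The two generating families thus have the same $*$-moments. ∎

### 5.2. Writing an arbitrary subset of the grid with finitely many conditions

Consider a mode system that includes two modes $T_1,T_2$ of weight $1/2$. By Lemma 2.4, its algebra is $B(\ell^2(\mathbb N^2))\bar\otimes N$, with a product state $\rho\otimes\chi$.

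The block diagonal elements are the bounded maps $y:\mathbb N^2\to N$. We call them *functions*, and *scalar functions* if their values lie in $\mathbb C$. On functions,
$$\theta_1(y)(n+1,m)=y(n,m),\qquad \theta_1(y)(0,m)=0,$$
and similarly for $\theta_2$.

Below we impose equations between phases that have complex coefficients. To do so, we expand such an equation as $f+ig=0$, with $f,g$ static polynomials, and impose $f=g=0$. This implies the original equation. It is equivalent to it when the phases are scalar functions, as they are in all our solutions.

**Lemma 5.4.** *(a) There are finitely many conditions on two phases whose unique solution is $w_1(n,m)=\xi^n$ and $w_2(n,m)=\xi^m$, where $\xi=e^i$. An element is a function if and only if it commutes with $w_1$ and $w_2$.*

*(b) For every $Y\subseteq\mathbb N^2$, there are finitely many conditions on three further reflections that have a unique solution. In this solution all entries are scalar functions, and one entry is $2\cdot1_Y-1$. The monomials in the conditions do not depend on $Y$.*

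*Proof.* (a) Impose $w_j=1-\theta_j(1)+\xi\,\theta_j(w_j)$. The stated functions are solutions. The difference $y$ of two solutions satisfies $y=\xi^kT_j^kyT_j^{*k}$ for all $k$. Since $T_j^{*k}\to0$ strongly, $y=0$. The last claim holds because $\xi$ has infinite order.

(b) Take phases $u,u'$, and use (a) to require that they are functions. Impose
$$\begin{gathered}
u(0,0)=\zeta,\qquad u(n+1,m)=u(n,m+1)^4,\qquad u(0,m+1)=u'(0,m)^4,\\
u'(n,0)=u(n,0),\qquad u'(n+1,m)=u'(n,m+1),
\end{gathered}$$
for all $n,m$, where the unimodular number $\zeta$ is chosen below. Each of these five families is a single polynomial equation. For instance, the second and third are
$$\theta_1(1)\theta_2(1)\big(\theta_2(u)-\theta_1(u)^4\big)=0,\qquad (1-\theta_1(1))\theta_2(1)\big(u-\theta_2(u')^4\big)=0.$$

Enumerate $\mathbb N^2$ along successive antidiagonals:
$$(0,0),\ (0,1),\ (1,0),\ (0,2),\ (1,1),\ (2,0),\dots$$
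The function $u'$ carries the last value of $u$ on each antidiagonal back to the start of that antidiagonal. By induction the equations have a unique solution, and $u$ takes the value $\zeta^{4^k}$ at point number $k$, counted from $0$.

Let $\varepsilon_k=0$ if point number $k$ lies in $Y$, and $\varepsilon_k=2$ otherwise. Put
$$t=\sum_{k\ge0}\varepsilon_k4^{-k-1},\qquad \zeta=e^{2\pi it}.$$
The fractional part of $4^kt$ lies in $[0,1/6]$ if $\varepsilon_k=0$, and in $[1/2,2/3]$ if $\varepsilon_k=2$. So $c=\operatorname{Re}u$ is at least $1/2$ on $Y$ and at most $-1/2$ outside $Y$.

Finally, take a reflection $\operatorname{diag}(o,o)$, require that $o$ is a function, and impose
$$\operatorname{Re}(\rho\otimes\chi)(oc)=\rho(|c|).$$
The right-hand side is a number determined by $Y$. The element $|c|-oc$ is positive, and the state is faithful. So this condition holds exactly when $o=\operatorname{sgn}(c)=2\cdot1_Y-1$. ∎

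### 5.3. Proof of Theorem D

Enumerate by $m\in\mathbb N$ all elementary relations that hold for triples of the $g_n$. Let relation $m$ have type $t(m)$ and involve $g_{n_1(m)},g_{n_2(m)},g_{n_3(m)}$. For each type $t$, write its equation as $f_t=0$. Define finitely many subsets of $\mathbb N^2$ by
$$Y_i=\{(n_i(m),m):m\in\mathbb N\}\quad(i=1,2,3),\qquad Y'_t=\{(n,m):t(m)=t\}.$$

We define a mode system on $(B(\ell^2(\mathbb N^2))\bar\otimes M_1,\rho\otimes\varphi_1)$. Its modes are $T_1,T_2,S_1,\dots,S_d$. Its reflections are those of Lemma 5.4 for the sets $Y_i$ and $Y'_t$, together with the matrix-valued functions
$$G(n,m)=g_n,\qquad L_i(n,m)=g_{n_i(m)}\quad(i=1,2,3).$$
All entries are static, and together with the modes they generate the algebra. The system satisfies the conditions of Lemma 5.4 and the following finitely many conditions:

1. the entries of $G,L_1,L_2,L_3$ commute with the real and imaginary parts of $w_1,w_2$;
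2. $\theta_2(G)=\theta_2(1)G$ and $\theta_1(L_i)=\theta_1(1)L_i$;
3. $1_{Y_i}(G-L_i)=0$ for $i=1,2,3$;
4. $1_{Y'_t}\,f_t(L_1,L_2,L_3)=0$ for every type $t$;
5. the expectation of $(1-\theta_1(1))G_{12}$ has real part $\tau_0(a_0)/2$.

Consider any mode system of the same signature that satisfies all these conditions. Write its pair as $(B(\ell^2(\mathbb N^2))\bar\otimes N,\rho\otimes\chi)$. Its remaining modes $\tilde S_j$ lie in $N$, and the auxiliary reflections are the scalar functions given by Lemma 5.4.

By (1) and (2), $G(n,m)$ is a reflection $\tilde g_n\in M_2(N)$ that depends only on $n$, while $L_i(n,m)$ depends only on $m$. The entries of $\tilde g_n$ are static for $\chi$, because the entries of $G$ and the diagonal matrix units are static.

By (3), $L_i(n,m)=\tilde g_{n_i(m)}$. Condition (4) now says that the $\tilde g_n$ satisfy every elementary relation of the $g_n$. Condition (5) says that $\operatorname{Re}\chi((\tilde g_0)_{12})=\tau_0(a_0)$.

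Since the mode system generates its algebra, the $\tilde S_j$ and the entries of the $\tilde g_n$ generate $N$. Lemma 5.3 therefore identifies this mode system with ours. So ours is finitely determined.

By Theorem 4.2, the pair
$$\big(M_k(\mathbb C)\otimes B(\ell^2(\mathbb N^{d+2}))\bar\otimes M,\ \ \mathrm{tr}\otimes\rho\otimes\omega_\mu\otimes\varphi\big)$$
can be self-tested, where $k=2^{d+5}$. The number of reflections and the monomials in the conditions depend only on $d$, which bounds the number of questions. The bound on the answers is part of Definition 3.3. ∎

## 6. Every hyperfinite factor occurs in a self-test

We use the classification of Connes, Krieger and Haagerup in the following form [Con76, Kri76, Haa87]. Every hyperfinite factor of type $\mathrm{III}$ with separable predual is the von Neumann algebra $L(\mathcal S)$ of an ergodic nonsingular equivalence relation $\mathcal S$ on a standard probability space, where $\mathcal S$ is an increasing union of Borel equivalence relations $\mathcal S_n$ with finite classes.

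The next lemma is a standard rounding argument for cocycles.

**Lemma 6.1.** *There is an equivalent probability measure for which the Radon–Nikodym cocycle of $\mathcal S$ takes values in $\Lambda=\{2^a3^b:a,b\in\mathbb Z\}$.*

*Proof.* We may take $\mathcal S_0$ to be equality. Suppose that the cocycle already takes values in $\Lambda$ on $\mathcal S_n$. Choose measurably a representative of each $\mathcal S_n$-class. In each $\mathcal S_{n+1}$-class, choose one of these representatives as a base point.

Multiply the measure by a function that is constant on $\mathcal S_n$-classes and equals $1$ at the base points. Since $\Lambda$ is dense in $(0,\infty)$, we can choose this function measurably, with logarithm bounded by $2^{-n}$ in absolute value, so that the cocycle between each representative and its base point lies in $\Lambda$.

The cocycle on $\mathcal S_n$ is unchanged, and on $\mathcal S_{n+1}$ it now takes values in $\Lambda$. The product of the multipliers converges uniformly to a function bounded above and away from zero. Normalizing the resulting measure proves the lemma. ∎

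*Proof of Theorem A.* Type $\mathrm I$ is covered by Corollary 3.5, and type $\mathrm{II}_1$ by Corollary 4.4. The hyperfinite $\mathrm{II}_\infty$ factor is $B(\ell^2)\bar\otimes\mathcal R$. It is covered by Theorem D applied to $\mathcal R=\bigotimes_{\mathbb N}M_2(\mathbb C)$, with its trace and entrywise conjugation.

Now let $M=L(\mathcal S)$ have type $\mathrm{III}$, and let $\varphi$ be the state associated with the measure of Lemma 6.1 [FM77]. The algebra $M$ is generated by the partial isometries of those partial Borel bijections in $\mathcal S$ on whose graph the cocycle is constant. Each of them has a weight in $\Lambda$.

Complex conjugation on $L^2(\mathcal S)$ commutes with these partial isometries and fixes the vector implementing $\varphi$. It therefore gives a real structure with $\varphi\circ\kappa=\overline\varphi$. By Theorem D, the factor $B(\ell^2)\bar\otimes M\cong M$ can be self-tested.

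Every application of Theorem D used a group of rank at most two. This gives the absolute bound on the numbers of questions and answers. ∎

**Remark 6.2.** The description of the factor is carried by the real entries of the correlation, through the digits in Lemma 5.4. Some use of real parameters is unavoidable, since there are uncountably many hyperfinite factors. By weak\* compactness, if the correlations of a sequence of strategies converge to one of our self-tests, then all joint moments of the measurements converge to their ideal values. We do not obtain a rate for this convergence.

## 7. A factor of type II∞ can be self-tested exactly when it is real

**Lemma 7.1.** *Every von Neumann algebra that can be self-tested has a real structure.*

*Proof.* Take the cyclic strategy of the self-test. The same operators on the conjugate Hilbert space form a cyclic strategy with the same correlation. Hence there is an antiunitary $U$ that fixes $\psi$ and commutes with all measurement operators. By cyclicity, $U^2=1$. The map $x\mapsto UxU$ is a real structure on Alice's algebra. ∎

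*Proof of Theorem C.* Necessity is Lemma 7.1. Conversely, let $M$ have type $\mathrm{II}_\infty$ and a real structure $\kappa$. Choose a nonzero finite projection $q$, and put $p=q\vee\kappa(q)$. Then $p$ is finite and $\kappa(p)=p$.

Thus $N=pMp$ is a $\mathrm{II}_1$ factor with a real structure. By uniqueness, its trace satisfies $\tau\circ\kappa=\overline\tau$. Theorem D, with $\Lambda=\{1\}$, shows that $B(\ell^2)\bar\otimes N\cong M$ can be self-tested. ∎

We do not know whether every type $\mathrm{III}$ factor with separable predual and a real structure can be self-tested without the hypothesis on weights in Theorem D. In type $\mathrm{II}_1$, a self-tested factor must be generated by finitely many real elements, so the corresponding question is tied to the generator problem.
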